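\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[lmargin=3.3cm,rmargin=3.3cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Uu}{\mathcal{U}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cent}{Cent}

\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{rmk}[defi]{Remark}

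\begin{document}

\title{Invariant symbols without invariant quantisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Using a Fourier transform to encode families of symbols as single invariant symbols, we construct a nilpotent homogeneous space with an invariant symbol which is not the symbol of an invariant differential operator, and is not even integral over the ring of such symbols. Thus the Poincar\'e--Birkhoff--Witt theorem fails for algebras of invariant operators, which answers a question raised by Cattaneo--Torossian. We then allow the operators to act on arbitrary line bundles. From intersections of two quadrics we obtain a homogeneous space on which one symbol is obstructed for all twists but two. As an application we show that no choice of quantum shift yields a Duflo isomorphism for this space.
\end{abstract}

\tableofcontents

\section{Introduction}

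Let $G$ be a connected complex linear algebraic group and $H$ a connected closed subgroup, with Lie algebras $\g$ and $\h$. For a character $\chi$ of $\h$ we put $\h_\chi=\{Y-\chi(Y)\mid Y\in\h\}$ and
$$\Dd_\chi=\big(\Uu\g/\Uu\g\cdot\h_\chi\big)^{\h},\qquad \Pp_\chi=\big(\Sym\g/\Sym\g\cdot\h_\chi\big)^{\h}.$$
By \cite{Koo}, $\Dd_\chi$ is the algebra of $G$-invariant differential operators on $G/H$, twisted by $\chi$. Operators on functions correspond to $\chi=0$, and operators on half-densities to $\delta=\frac12\tr\ad_{\g/\h}$. The classical counterpart $\Pp_\chi$ is a Poisson algebra. Elements of $\Pp_0=\Sym(\g/\h)^H$ are called \emph{invariant symbols}.\footnote{All groups in our examples are defined over $\mathbb{R}$, and the algebras depend only on $(\g,\h,\chi)$. The results therefore apply to real homogeneous spaces as well.}

Taking principal symbols gives an injection $\gr\Dd_\chi\hookrightarrow\Pp_0$. If $\h$ has an $H$-stable complement in $\g$, symmetrisation shows that it is bijective, so that $\Dd_0$ and $\Pp_0$ are isomorphic as filtered vector spaces. Cattaneo and Torossian point out in the introduction of \cite{CT} that it is not known whether such an isomorphism exists for general pairs.\footnote{We understand the question in the filtered sense. The steps of both filtrations are finite-dimensional, so it amounts to the equality $\gr\Dd_0=\Pp_0$.} Describing the associated graded algebra is also the first of the difficulties listed in Torossian's survey \cite[1.2]{Tor}. Calaque--C\u{a}ld\u{a}raru--Tu \cite{CCT} determined when the filtration of the whole $\h$-module $\Uu\g/\Uu\g\cdot\h$ splits, and showed that it need not do so. Their criterion is sufficient for $\gr\Dd_0=\Pp_0$, but its failure does not decide whether the \emph{invariant} symbols lift.

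We show that the answer is negative already for nilpotent groups. Here $\delta=0$, so there is no difference between functions and half-densities.

\begin{thm}\label{thm:nilpotent}
There exist a unipotent group $G$ of dimension $25$, an abelian subgroup $H$ of dimension $3$, and an invariant symbol $s$ of order $4$ on $G/H$, such that $s$ is not integral over $\gr\Dd_0$. In particular, no positive power of $s$ is the symbol of an invariant differential operator, and $\Dd_0$ and $\Pp_0$ are not isomorphic as filtered vector spaces.
\end{thm}

The obstruction is a cubic identity in the Weyl algebra, of Groenewold--van Hove type. Related obstructions to invariant star products for nilpotent Lie algebras were found by Arnal--Cortet--Molin--Pinczon \cite{ACMP} and Tang \cite{Tang}. A semidirect product allows us to concentrate such an obstruction in one invariant symbol. The proof also shows that invariant operators and invariant symbols can define different subsets of the cotangent bundle.

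\begin{cor}\label{cor:solvable}
There is a solvable homogeneous space with a covector at which the symbols of all invariant operators of positive order vanish, while some homogeneous invariant symbol of positive order does not.
\end{cor}

One may try to remove such defects by changing the twist $\chi$, by passing to centres, or by forgetting the filtration. Our second example shows that the three modifications together do not suffice. We write $\Cent$ for the centre of an associative or a Poisson algebra.

\begin{thm}\label{thm:twists}
There exists a pair $H\subset G$, of dimensions $33$ and $81$, with the following properties.
\begin{enumerate}
\item[(a)] The Poisson bracket of $\Pp_0$ vanishes, and $\Dd_\delta$ is commutative.
\item[(b)] For all characters $\chi$ of $\h$ outside two classes modulo characters of $\g$, we have $\gr\Dd_\chi\neq\Pp_0$, and $\Cent(\Dd_\chi)$ is not isomorphic to $\Pp_0$ as an abstract $\C$-algebra. The two excluded classes contain neither $0$ nor $\delta$.
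\end{enumerate}
\end{thm}

Let us call a character $\delta'$ of $\h$ a \emph{quantum shift} if $\Cent(\Dd_{\lambda+\delta'})\cong\Cent(\Pp_\lambda)$ for all complex characters $\lambda$ of $\h$. Duflo's conjecture \cite{Duf86}, which extends his theorem on the centre of $\Uu\g$ \cite{Duf77}, predicts isomorphisms of this form. It appears in the literature with the shift $\delta$ and also without a shift; see \cite{CT,Tor}. It was proved by Knop for $G$ and $H$ reductive \cite{Knop}, and by Rybnikov for Heisenberg groups extended by a compact stabiliser \cite{Ryb}. Theorem \ref{thm:twists} contradicts both normalisations, and it rules out every other one too.

\begin{cor}\label{cor:shift}
The pair of Theorem \ref{thm:twists} has no quantum shift.
\end{cor}

Apart from standard facts, the proof of Theorem \ref{thm:twists} uses one external result, the description of symmetric tensors on an intersection of two quadrics by Beauville--Etesse--H\"oring--Liu--Voisin \cite{BEHLV}. The stabiliser in that example is not reductive and there is no invariant measure. We make no claim about centres for symmetric, Riemannian or nilpotent spaces, or about localised centres as studied in \cite{Ryb}.

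\section{Twisted differential operators}

We fix conventions in \ref{ssec:conventions}. In \ref{ssec:fourier} we describe the class of homogeneous spaces from which both examples are taken.

\subsection{Conventions}\label{ssec:conventions}

A \emph{twist} on a smooth variety $Z$ is a formal product $\Ll$ of complex powers of line bundles. It has a sheaf of algebraic differential operators, with associated graded $\Sym T_Z$. We let these operators act on local analytic sections of $\Ll$. A \emph{symbol} is a global section of $\Sym T_Z$.

Transposition is an anti-isomorphism between operators on $\Ll$ and operators on $\omega_Z\otimes\Ll^{-1}$. It multiplies symbols of order $k$ by $(-1)^k$. On $G/H$ it gives
\begin{equation}\label{eqn:transpose}
\Dd_\chi^{\mathrm{op}}\cong\Dd_{2\delta-\chi}.
\end{equation}

Let $f\colon Z\to U$ be a morphism to a vector space. An operator is called \emph{vertical} if it commutes with $f^*\Oo(U)$, and a symbol is called vertical if it Poisson commutes with $f^*\Oo(U)$. Where $f$ is smooth, vertical symbols are sections of $\Sym T_{Z/U}$. Vertical operators and symbols restrict to the fibres over regular values, compatibly with products, brackets and transposition. If $Z$ is irreducible and $f$ is dominant, they are determined by their restrictions to general fibres.

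\subsection{The Fourier transform}\label{ssec:fourier}

Let $K$ be a connected linear algebraic group, $P$ a connected closed subgroup, $U$ a finite-dimensional $K$-module and $W\subset U$ a $P$-submodule. We put
$$Y=K/P,\qquad G=K\ltimes U^*,\qquad H=P\ltimes W^\perp .$$
Then $X=G/H$ is the vector bundle $K\times_PW^*$ over $Y$. The dual bundle $Z=K\times_PW$ is a subbundle of $Y\times U$, and we let $f\colon Z\to U$ be the projection. The next lemma is a form of the usual Fourier transform on a vector bundle (cf. \cite{Bry}).

\begin{lemma}\label{lemma:fourier}
Let $\Ll$ be a $K$-equivariant twist on $Y$. The algebra of $G$-invariant operators on $\omega_X^{1/2}\otimes\Ll$ is isomorphic to the algebra of $K$-invariant vertical operators on $\omega_Z^{1/2}\otimes\Ll$. Likewise, $\Pp_0$ is isomorphic to the Poisson algebra of $K$-invariant vertical symbols on $Z$.
\end{lemma}

\begin{proof}
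Locally on $Y$ choose dual fibre coordinates $x_i$ on $X$ and $w_i$ on $Z$. We obtain an isomorphism of the two algebras of operators by taking the identity on operators along $Y$, and sending $\partial_{x_i}\mapsto w_i$ and $x_i\mapsto-\partial_{w_i}$.

The Lie derivative of half-densities along $x_i\partial_{x_j}$ is $\frac12(x_i\partial_{x_j}+\partial_{x_j}x_i)$. Its image is the Lie derivative along the dual vector field $-w_j\partial_{w_i}$. Hence the Lie derivative along any infinitesimal automorphism of the vector bundle $X$ goes to the Lie derivative along the dual one. These operators generate the algebra, together with $\Oo_Y$, the fibrewise translations and the fibrewise linear functions. So the isomorphism is independent of the coordinates, and it is $K$-equivariant.

An element $v\in U^*$ acts on $X$ by a fibrewise translation, whose image is the function $f^*v$. Thus $U^*$-invariance corresponds to verticality. The same formulas apply to symbols.
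\end{proof}

\section{Nilpotent homogeneous spaces}

This section proves Theorem \ref{thm:nilpotent} and Corollary \ref{cor:solvable}. We use the construction of \ref{ssec:fourier} with $W=U$, where $U$ is itself a space of symbols on $Y$.

\subsection{The tautological symbol}

Let $Y=\C^2$, with coordinates $(x,u)$, and let $K$ be the five-dimensional unipotent group of transformations
$$(x,u)\mapsto(x+c,\;u+p(x)),\qquad c\in\C,\quad \deg p\le3 .$$
The stabiliser $P$ of the origin is abelian of dimension $3$. We write $\xi$ and $\eta$ for the symbols of $\partial_x$ and $\partial_u$. For $j=1,2,3$ let $\theta_j$ be the commutator with the vector field $\frac1jx^j\partial_u$. On symbols which do not depend on $u$ it acts by
\begin{equation}\label{eqn:classical}
\theta_j=-x^{j-1}\eta\,\frac{\partial}{\partial\xi}.
\end{equation}
It follows that the $20$-dimensional space of cubic symbols
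$$U=\big\langle\,x^a\xi^b\eta^{3-b}\;\big|\;a,b\ge0,\ a+2b\le7\,\big\rangle$$
is a $K$-module. It contains $\xi^3$, $x\xi^3$ and the $K$-fixed vector $\eta^3$.

We put $G=K\ltimes U^*$ and $H=P$. The group $G$ is unipotent of dimension $25$, and $G/H=Y\times U^*$. Operators commuting with the translations by $U^*$ have constant coefficients along $U^*$. Therefore an invariant operator is a finite sum $R=\sum_dR_d$ of $K$-equivariant polynomial maps
$$R_d\colon U\to\{\text{differential operators on }Y\},$$
where $R_d$ is homogeneous of degree $d$. If $R$ has order $n$, the values of $R_d$ have order at most $n-d$, and the principal symbol of $R$ at $(\zeta,v)\in T^*Y\times U$ is
\begin{equation}\label{eqn:symbol}
\sigma_n(R)(\zeta,v)=\sum_d\sigma_{n-d}\big(R_d(v)\big)(\zeta).
\end{equation}
In the same way, invariant symbols are the $K$-invariant polynomials on $T^*Y\times U$.

\begin{defi}
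The \emph{tautological symbol} is $s(\zeta,v)=v(\zeta)$. It is an invariant symbol of order $4$ on $G/H$.
\end{defi}

\subsection{A cubic identity}

\begin{lemma}\label{lemma:cubic}
Every $K$-equivariant linear map $\Phi$ from $U$ to the differential operators on $Y$ satisfies $\Phi(\eta^3)=0$.
\end{lemma}

\begin{proof}
Since $\partial_u$ acts trivially on $U$, the values of $\Phi$ lie in the centraliser $\C\langle x,\partial_x\rangle[\partial_u]$ of $\partial_u$. On this algebra consider the commuting maps
$$D(T)=xT-Tx,\qquad m(T)=\tfrac12(xT+Tx).$$
Left and right multiplication by $x$ are $m+\frac12D$ and $m-\frac12D$. Hence
$$\theta_1=\partial_u\,D,\qquad\theta_2=m\,\theta_1,\qquad\theta_3=\big(m^2+\tfrac1{12}D^2\big)\theta_1 .$$
By \eqref{eqn:classical}, the relations $\theta_3(\xi^3)=\theta_2(x\xi^3)$ and $\theta_1(x\xi^3)=\theta_2(\xi^3)$ hold in $U$. Equivariance now gives
$$\theta_3\Phi(\xi^3)=\theta_2\Phi(x\xi^3)=m\,\theta_1\Phi(x\xi^3)=m\,\theta_2\Phi(\xi^3)=m^2\theta_1\Phi(\xi^3).$$
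Comparing with the formula for $\theta_3$, we find $D^2\theta_1\Phi(\xi^3)=0$, and so $\theta_1^3\Phi(\xi^3)=0$. The lemma follows, because $\theta_1^3(\xi^3)=-6\eta^3$.
\end{proof}

\begin{cor}\label{cor:vanishing}
Every invariant operator $R=\sum_dR_d$ satisfies $R_d(\eta^3)=0$ for all $d\ge1$.
\end{cor}

\begin{proof}
The derivative $\Phi$ of $R_d$ at the fixed point $\eta^3$ is linear and equivariant. By Euler's identity and Lemma \ref{lemma:cubic} we have $d\cdot R_d(\eta^3)=\Phi(\eta^3)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nilpotent}]
Let $\zeta$ be the covector $du$ at the origin of $Y$, and consider the line $\zeta_t=(\zeta,t\eta^3)$, $t\in\C$. By \eqref{eqn:symbol} and Corollary \ref{cor:vanishing}, every element of $\gr\Dd_0$ is constant on this line. On the other hand $s(\zeta_t)=t$. An equation of integral dependence for $s$ would thus give a monic polynomial over $\C$ which vanishes at every $t$, and this is absurd.

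In particular $s\notin\gr\Dd_0$. So the part of order at most $4$ has smaller dimension in $\Dd_0$ than in $\Pp_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:solvable}]
Enlarge $K$ and $P$ by the dilations $(x,u)\mapsto(x,cu)$. They preserve $U$, and $s$ remains invariant. The component $R_0$ of an invariant operator commutes with $\partial_x$, $\partial_u$ and $x\partial_u$, so it is a polynomial in $\partial_u$. Invariance under dilations makes it a constant. Hence the symbol of every invariant operator of positive order vanishes at $\zeta_1$, whereas $s(\zeta_1)=1$.
\end{proof}

\begin{rmk}
On a space with an invariant volume form, an invariant symbol $s$ of order $2$ is the symbol of the invariant operator $\varphi\mapsto\operatorname{div}(s\cdot d\varphi)$. We do not know whether order $4$ can be lowered to $3$ in Theorem \ref{thm:nilpotent}.
\end{rmk}

\section{Arbitrary twists}

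We now turn to Theorem \ref{thm:twists}. The pair and a distinguished symbol $r$ are constructed in \ref{ssec:flags}, and commutativity is established in \ref{ssec:fibres}. In \ref{ssec:obstruction} we compute the obstruction to quantising $r$. In \ref{ssec:grading} we show that the abstract algebra structure detects this obstruction.

\subsection{Flags and pairs of quadrics}\label{ssec:flags}

Let $E=\C^6$ and let $Q$ be the space of quadratic forms on $E$. We write $b_i$ for the symmetric bilinear form with $b_i(x,x)=q_i(x)$. Let $Y=\SL_6/P_0$ be the variety of flags $\ell\subset\Pi\subset E$ with $\dim\ell=1$ and $\dim\Pi=3$. Consider the vector bundle
$$Z=\{(\ell,\Pi,q_1,q_2)\in Y\times Q^2\mid q_1|_\Pi=0,\ q_2|_\ell=0\}$$
over $Y$, with its projection $f\colon Z\to Q^2$. Its fibre over the base point is denoted by $W_1$. The group $K_1=\SL_6\times\G_a$ acts on $Z$, where $\G_a$ acts trivially on $Y$ and by
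$$(q_1,q_2)\mapsto(q_1,\;q_2+cq_1)$$
on $Q^2$. For $\alpha,\beta\in\C$ we have the twist $\Ll(\alpha,\beta)=(\ell^*)^\alpha\otimes(\det\Pi^*)^\beta$.

\begin{defi}
Let $A$ be the Poisson algebra of $K_1$-invariant vertical symbols on $Z$, and $B(\alpha,\beta)$ the algebra of $K_1$-invariant vertical operators on $\Ll(\alpha,\beta)$.
\end{defi}

These algebras are domains, graded by the dilations of $Q^2$. The centre of $\SL_6$ acts through dilations by cube roots of unity, so all degrees are multiples of $3$. We write $A_d$ and $B(\alpha,\beta)_d$ for the parts of degree $3d$. Then $\gr B(\alpha,\beta)_d\subset A_d$.

\begin{lemma}\label{lemma:finite}
The spaces $A_d$ are finite-dimensional, they vanish for $d<0$, and $A_0=\C$.
\end{lemma}

\begin{proof}
The fibres of $f$ embed in $Y$. Hence an element of $A_d$ is determined by a $P_0$-invariant element of $\Sym^{3d}W_1^*\otimes\Sym(\mathfrak{sl}_6/\mathfrak{p}_0)$. There is a cocharacter of $P_0$ all of whose weights on $\mathfrak{sl}_6/\mathfrak{p}_0$ are positive. Invariance under it bounds the order by a constant multiple of $d$.
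\end{proof}

For a graded algebra $C=\bigoplus_{d\ge0}C_d$ we define
$$C^\sharp=\bigoplus_{d\ge0}C_d\otimes\C[z_1,z_2]_d .$$
To obtain the pair of Theorem \ref{thm:twists}, we apply \ref{ssec:fourier} to
$$K=K_1\times\G_m,\qquad P=P_0\times\G_a\times\G_m,\qquad U=Q^2\oplus\C^2,\qquad W=W_1\oplus\C^2 .$$
Here $K_1$ acts trivially on $\C^2$, and $\G_m$ acts with weight $1$ on $Q^2$ and weight $-3$ on $\C^2$. We have $\dim G=37+44$ and $\dim H=26+7$.

\begin{lemma}\label{lemma:dictionary}
We have $\Pp_0\cong A^\sharp$. The characters $\chi$ of $\h$, modulo characters of $\g$, correspond bijectively to pairs $(\alpha,\beta)\in\C^2$, in such a way that $\Dd_\chi\cong B(\alpha,\beta)^\sharp$. The characters $\delta$ and $0$ correspond to $(-\frac12,-\frac12)$ and $(2,4)$.
\end{lemma}

\begin{proof}
A character of $\h$ vanishes on $W^\perp$, because $\G_m$ acts there with non-zero weight. Its components along $\G_a$ and $\G_m$ extend to $\g$ and do not affect $\Dd_\chi$. The remaining component is a character of $\mathfrak p_0$, that is, a twist on $Y$. The isomorphisms now follow from Lemma \ref{lemma:fourier}, in which the dual bundle is $Z\times\C^2$.

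We have $\omega_Y=\Ll(-3,-5)$. The bundle with fibre $W^*$ has determinant $\det\Sym^2\Pi^*\otimes(\ell^*)^2=\Ll(2,4)$. Thus $\omega_Z=\Ll(-1,-1)$ and $\omega_X=\Ll(-5,-9)$, which gives the last assertion.
\end{proof}

We construct two elements of $A_1$. At a point of $Z$ choose a basis $e_1,\dots,e_6$ of $E$ of determinant $1$, with $\ell=\langle e_1\rangle$ and $\Pi=\langle e_1,e_2,e_3\rangle$. The form $b_1$ pairs $\Pi$ with $E/\Pi$. Let
$$y=\det\big(b_1(e_i,e_{3+j})\big)_{1\le i,j\le3},\qquad\text{so that}\qquad y^2=-\det q_1 .$$
The adjugate matrix defines vectors $e_1^\vee,e_2^\vee,e_3^\vee\in E/\Pi$, quadratic in $q_1$, with $b_1(e_i,e_j^\vee)=y\delta_{ij}$. We define tangent vectors $v_1\in\Hom(\Pi/\ell,E/\Pi)$ and $v_2\in\Hom(\ell,\Pi/\ell)$ of $Y$ by
$$v_1(e_2)=e_3^\vee,\qquad v_1(e_3)=-e_2^\vee,\qquad v_2(e_1)=b_2(e_1,e_2)\,e_3-b_2(e_1,e_3)\,e_2 .$$
The vector $v_1$ fixes $\ell$ and preserves the condition $q_1|_\Pi=0$. The vector $v_2$ fixes $\Pi$ and preserves $q_2|_\ell=0$. So both are tangent to the fibres of $f$.

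They depend on the basis only through the area form on $\Pi/\ell$ dual to $e_2\wedge e_3$. The vector $v_1$ is proportional to this form, and $v_2$ to its inverse. With $L=\Lambda^2(\Pi/\ell)^*=\Ll(-1,1)$ we therefore have morphisms
$$v_1\colon L\to T_Z,\qquad v_2\colon L^{-1}\to T_Z .$$
They are equivariant under $\SL_6$, and also under $\G_a$ since $b_1$ vanishes on $\Pi$.

\begin{defi}
We put $r=v_1v_2$. It is a symbol of order $2$ on $Z$, quadratic in $q_1$ and linear in $q_2$. Thus $y,r\in A_1$.
\end{defi}

\subsection{The general fibre}\label{ssec:fibres}

For non-degenerate $q_1$, the isotropic three-dimensional subspaces form two families, each isomorphic to $\PP^3$. We choose one, and let $F\subset Y$ be the corresponding variety of flags. It is homogeneous under $\SO(q_1)$, and it is a $\PP^1$-bundle over the quadric $q_1=0$.

A general pair can be written as $q_1=\sum x_a^2$ and $q_2=\sum\mu_ax_a^2$, with distinct $\mu_a$. The fibre of $f$ over it has two components, each of the form
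$$M=\{(\ell,\Pi)\in F\mid q_2|_\ell=0\}.$$
The fourfold $M$ has two projections
$$N\xleftarrow{\ \pi_1\ }M\xrightarrow{\ \pi_2\ }\PP^3,$$
where $N\subset\PP^5$ is the smooth threefold $q_1=q_2=0$. The map $\pi_1$ is a $\PP^1$-bundle with relative tangent bundle $v_1(L)$. The general fibre of $\pi_2$ is a smooth conic, on which $L$ has degree $-2$. Where $v_2\ne0$, the map $\pi_2$ is smooth with relative tangent bundle $v_2(L^{-1})$.

\begin{thm}[{\cite[Theorem, part a)]{BEHLV}}]\label{thm:BEHLV}
Let $N$ be a smooth complete intersection of two quadrics of dimension at least $2$. Then $H^0(N,\Sym T_N)$ is the symmetric algebra on $H^0(N,\Sym^2T_N)$. In particular $H^0(N,\Sym^kT_N)=0$ for odd $k$.
\end{thm}

\begin{lemma}\label{lemma:odd}
We have $H^0(M,\Sym^kT_M)=0$ for odd $k$.
\end{lemma}

\begin{proof}
We first check that $v_2$ vanishes only in codimension at least $2$. If it vanishes at $(\langle x\rangle,\Pi)$, then the vector $\mu x=(\mu_ax_a)$ lies in $\Pi^\perp=\Pi$. Hence $\sum\mu_a^2x_a^2=0$, and this equation defines a surface in $N$. Moreover $x$ and $\mu x$ are independent, since the coordinate vectors are not isotropic. They span an isotropic plane, which lies in exactly one $\Pi$ of the chosen family. So the zero locus has dimension at most $2$.

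Let $\varphi$ be a section of $\Sym^kT_M$, with $k$ odd. Its image in $\pi_1^*\Sym^kT_N$ vanishes by Theorem \ref{thm:BEHLV}. Thus $\varphi=v_1\varphi'$ for a section $\varphi'$ of $\Sym^{k-1}T_M\otimes L$. The image of $\varphi'$ in $\pi_2^*\Sym^{k-1}T_{\PP^3}\otimes L$ vanishes, because $L$ is negative on the conics.

For $k=1$ this says $\varphi'=0$. For $k\ge3$ it gives $\varphi'=v_2\varphi''$, where $\varphi''$ is a section of $\Sym^{k-2}T_M$ on the locus $v_2\neq0$. This section extends to $M$, and it vanishes by induction.
\end{proof}

\begin{cor}\label{cor:commutative}
The Poisson bracket of $A$ vanishes, and $B(-\frac12,-\frac12)$ is commutative.
\end{cor}

\begin{proof}
By Lemma \ref{lemma:odd}, $A$ is concentrated in even orders. The bracket of two symbols of even order has odd order, so it is zero.

Transposition is an anti-involution of $B(-\frac12,-\frac12)$. A non-zero element in its $(-1)$-eigenspace would have odd order, which is impossible. So the identity map is an anti-automorphism.
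\end{proof}

\subsection{The obstruction}\label{ssec:obstruction}

\begin{prop}\label{prop:obstruction}
If $r$ is the symbol of an element of $B(\alpha,\beta)$, then $(\alpha,\beta)$ equals $(-1,0)$ or $(0,-1)$.
\end{prop}

The argument runs as follows. On a single fibre $M$, the symbol $r$ can be quantised precisely when $\alpha+\beta=-1$, and the quantisation is unique up to a constant. Invariance under $\G_a$ fixes this constant. The resulting operator has a pole along $y=0$, with coefficient proportional to $\beta(\beta+1)$.

\subsubsection*{Quantisation for a non-degenerate form}

Fix a non-degenerate $q_1$ and a family $F$. We identify $\Lambda^2E$ with $\mathfrak{so}(q_1)$ by
$$(e\wedge e')(x)=b_1(e,x)\,e'-b_1(e',x)\,e .$$
For an orthonormal basis $\varepsilon_1,\dots,\varepsilon_6$ let $J_{ab}=\varepsilon_a\wedge\varepsilon_b$. On $E$ this is the vector field $x_a\partial_b-x_b\partial_a$, and it acts on each $\Ll(\alpha,\beta)$. We put
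$$\Delta(q_2)=\sum_{a,b,c}b_2(\varepsilon_a,\varepsilon_b)\,J_{ac}J_{bc},\qquad\tr q_2=\sum_aq_2(\varepsilon_a),\qquad\Omega_n=\sum_{a<b\le n}J_{ab}^2 .$$
The operator $\Delta(q_2)$ is a quantum version of one of Manakov's rigid body Hamiltonians \cite{Man}. Note that $\Delta(q_1)=2\Omega_6$.

On a flag variety the Casimir element acts on each twist by a scalar. This scalar is polynomial in the twist, so it is determined by the Borel--Weil theorem. On $F$ the twist $\Ll(\alpha,\beta)$ corresponds to the highest weight $(\alpha+\beta,\beta,\pm\beta)$. On the flag variety of $\SO_5$ the analogous twist corresponds to $(\alpha+\beta,\beta)$. The scalars by which $\Omega_6$ and $\Omega_5$ act are therefore
$$c_6=-(\alpha+\beta)(\alpha+\beta+4)-2\beta(\beta+1),\qquad c_5=-(\alpha+\beta)(\alpha+\beta+3)-\beta(\beta+1).$$
For $\alpha+\beta=-1$ we obtain
\begin{equation}\label{eqn:casimir}
\tfrac23c_6-c_5=-\tfrac13\beta(\beta+1).
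\end{equation}

Let $Z_F\subset F\times Q$ be the smooth divisor $q_2|_\ell=0$. It is a component of the fibre of $Z\to Q$ over $q_1$, and $y$ is a non-zero constant on it.

\begin{lemma}\label{lemma:manakov}
If $\alpha+\beta=-1$, then $\Delta$ induces a vertical operator on $\Ll(\alpha,\beta)|_{Z_F}$, with symbol $2r/y$.
\end{lemma}

\begin{proof}
For the first assertion it is enough to show that $\Delta(q_2)(q_2\psi)=q_2\,\Delta(q_2)\psi$ for local sections $\psi$ of $\Ll(\alpha-2,\beta)$ on $F$. By density we may assume $q_2=\sum\mu_ax_a^2$. Then $\Delta(q_2)=\sum_{a,b}\mu_aJ_{ab}^2$, and
$$J_{ab}q_2=2(\mu_b-\mu_a)x_ax_b,\qquad J_{ab}^2q_2=2(\mu_b-\mu_a)(x_a^2-x_b^2).$$
Put $q_3=\sum\mu_a^2x_a^2$. The terms with coefficient $\mu_a\mu_b$ cancel by antisymmetry, and $\sum x_a^2=0$ on $F$. So
\begin{equation}\label{eqn:commutator}
\Delta(q_2)(q_2\psi)-q_2\,\Delta(q_2)\psi=-4\sum_a\mu_a^2x_a\sum_bx_bJ_{ab}\psi-12q_3\psi .
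\end{equation}
We view $\psi$ as a function of a basis $(x,x',x'')$ of $\Pi$ with $x\in\ell$. A change of basis $g$ preserving $\ell$ multiplies it by $g_{11}^{\alpha-2}(\det g)^\beta$. The element $\sum_bx_bJ_{ab}=\varepsilon_a\wedge x$ sends the basis to $(x_ax,\,x_a'x,\,x_a''x)$. This is an infinitesimal change of basis whose first entry and trace both equal $x_a$. Hence
$$\sum_bx_bJ_{ab}\psi=(\alpha+\beta-2)\,x_a\psi=-3x_a\psi,$$
and \eqref{eqn:commutator} vanishes.

To compute the symbol at a point of $Z_F$, extend $e_1,e_2,e_3$ to a hyperbolic basis by vectors $e_j'$ lifting $e_j^\vee/y$. Let $(f_i)$ be this basis and $(f^i)$ the dual basis with respect to $b_1$. The symbol is the image in $\Sym^2T_F$ of
$$2\sum_{i,j}\sum_{k=1}^3b_2(f^i,f^j)\,(f_i\wedge e_k)(f_j\wedge e_k').$$
All the elements $f_i\wedge e_k$ stabilise the flag, except for $e_1'\wedge e_2$ and $e_1'\wedge e_3$. Using also $b_2(e_1,e_1)=0$, the sum reduces to
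$$2\,(e_2'\wedge e_3')\cdot\big(b_2(e_1,e_2)\,e_1'\wedge e_3-b_2(e_1,e_3)\,e_1'\wedge e_2\big)=2\,\frac{v_1}{y}\,v_2 .$$
\end{proof}

\subsubsection*{The two conditions on the twist}

The first condition is the usual first-order obstruction, as it occurs in the construction of Hitchin's connection \cite{Hit90}.

\begin{lemma}\label{lemma:level}
If $r|_M$ is the symbol of an operator on $\Ll(\alpha,\beta)|_M$, then $\alpha+\beta=-1$.
\end{lemma}

\begin{proof}
Put $c=\alpha+\beta+1$. By Lemma \ref{lemma:manakov}, there is also an operator with symbol $r|_M$ on $\Ll(\alpha-c,\beta)|_M$. Choose local frames of $\ell^*$ on $N$, with transition functions $g_{ij}$, and pull them back to $M$. Each frame identifies the two twists locally. The difference of the two operators then has order at most $1$, and we let $\xi_i$ be its first-order symbol. A change of frame conjugates one of the operators by $g_{ij}^{\pm c}$. Since $v_1(g_{ij})=0$, we get
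$$\xi_i-\xi_j=\pm c\,\{r,\log g_{ij}\}=\pm c\;v_2(\log g_{ij})\,v_1 .$$

Let $e\in H^1(M,L)$ be the class of the cocycle $v_2(\log g_{ij})$. We have shown that $c\,e$ maps to zero in $H^1(M,T_M)$. The map $H^1(M,L)\to H^1(M,T_M)$ is injective, because $H^0(M,\pi_1^*T_N)=H^0(N,T_N)=0$. On a smooth fibre $\Gamma$ of $\pi_2$, the map $v_2$ identifies $L$ with $\omega_\Gamma$, and $e|_\Gamma$ with the Chern class of the degree $2$ line bundle $\ell^*|_\Gamma$. So $e\neq0$, and therefore $c=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
Let $R\in B(\alpha,\beta)$ have symbol $r$. By Lemma \ref{lemma:level} we have $\alpha+\beta=-1$. The dilations of $q_2$ normalise the action of $K_1$, so we may assume that $R$ is homogeneous of degree $1$ in $q_2$.

Fix a non-degenerate $q_1$ and a family $F$. By $\GL_6$-equivariance, $q_1$ is a regular value of $Z\to Q$, so $R$ restricts to $Z_F$. The difference $R-\frac y2\Delta$ is a vertical operator of order at most $1$ on $Z_F$. By Lemma \ref{lemma:odd} it has order $0$, so it is a function. The map $Z_F\to Q$ is proper with connected general fibre, hence this function comes from $Q$. It is linear in $q_2$ and invariant under $\SO(q_1)$, so it is a multiple of $\tr q_2$.

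Replacing $q_2$ by $q_2+cq_1$ adds $2c\,c_6$ to $\Delta$ and $6c$ to $\tr q_2$, and it leaves $R$ unchanged. This determines the multiple:
\begin{equation}\label{eqn:R}
R|_{Z_F}=\frac y2\Big(\Delta(q_2)-\frac{c_6}3\tr q_2\Big).
\end{equation}

We now let $q_1$ degenerate. Write $E=\C^5\oplus\C\varepsilon$, with coordinates $(x_1,\dots,x_5,z)$, and put
$$q=x_1^2+\dots+x_5^2,\qquad q_1(t)=q+t^2z^2,\qquad q_2=z^2 .$$
Choose an isotropic flag $\ell\subset\Pi'\subset\C^5$ with $\dim\Pi'=2$, and a vector $w\in\C^5$ orthogonal to $\Pi'$ with $q(w)=-1$. The flag
$$p_t=\big(\ell,\ \Pi'\oplus\C(tw+\varepsilon)\big)$$
gives a curve $\gamma(t)=(p_t,q_1(t),q_2)$ in $Z$, defined for all $t\in\C$. Along it $y^2=-t^2$.

Let $\psi$ be a local section of $\Ll(\alpha,\beta)$ on $Y$ with $\psi(p_0)\neq0$, and pull it back to $Z$. For $t\ne0$ the functions $x_1,\dots,x_5,x_6=tz$ are orthonormal coordinates for $q_1(t)$, and $q_2=t^{-2}x_6^2$. Thus $\Delta(q_2)=t^{-2}(\Omega_6-\Omega_5)$ and $\tr q_2=t^{-2}$. Here $\Omega_5$ is an operator on $Y$ which does not depend on $t$. Equation \eqref{eqn:R} becomes
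$$(R\psi)(\gamma(t))=\frac y{2t^2}\Big(\tfrac23c_6\,\psi-\Omega_5\psi\Big)(p_t).$$
The left-hand side is holomorphic at $t=0$, while $y/t^2$ has a pole there. So the last factor vanishes at $t=0$.

The $\SO_5$-orbit of $p_0=(\ell,\Pi'\oplus\C\varepsilon)$ is the flag variety of $\SO_5$. Hence $(\Omega_5\psi)(p_0)=c_5\,\psi(p_0)$. By \eqref{eqn:casimir} we conclude that $\beta(\beta+1)=0$.
\end{proof}

\begin{rmk}
The following context is not needed for the proofs. The threefold $N$ is a moduli space of rank $2$ bundles on a curve of genus $2$ \cite{New}, and its symmetric tensors are the Hitchin Hamiltonians \cite{Hit87,BEHLV}. The pair $(q_1,F)$ determines a point of that curve. The condition $\alpha+\beta=-1$ plays the role of the critical level in the quantisation of Beilinson--Drinfeld \cite{BD}.
\end{rmk}

\subsection{Recovering the grading}\label{ssec:grading}

Proposition \ref{prop:obstruction} distinguishes two graded algebras. The variables $z_1,z_2$ were introduced to turn this into a statement about ungraded ones. The argument is a version of the reconstruction of a Cox ring from its part of degree zero, and it needs no finite generation.

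\begin{prop}\label{prop:grading}
Let $C=\bigoplus_{d\ge0}C_d$ be a graded commutative domain with $C_0=\C$. If $C^\sharp\cong A^\sharp$ as $\C$-algebras, then $\dim C_1\ge\dim A_1$.
\end{prop}

\begin{proof}
On $C[z]=C[z_1,z_2]$ we define the \emph{weight} to be the degree in $C$ minus the degree in $z$. We write $C[z]_{(m)}$ for the part of weight $m$, so that $C^\sharp=C[z]_{(0)}$. The same notation is used for $A$.

Since $C\ne\C$, the element $\tau=z_2/z_1$ lies in the fraction field of $C^\sharp$. For $d\ge0$ put
$$I_d=\{\rho\in C^\sharp\mid\rho\tau^d\in C^\sharp\}=z_1^d\,C[z]_{(d)} .$$
Then $I_d/(I_{d+1}+\tau I_{d+1})\cong C_d$.

We compute the same quotient after transporting $\tau$ by the given isomorphism. We have $A^\sharp=S^H$, where $S=\Sym(\g/\h)$ is the ring of polynomials on $\h^\perp=\mathfrak p^\perp\oplus W$. Write $\tau=w_2/w_1$ with $w_1,w_2\in S$ coprime. As $\tau$ is invariant, $w_1$ and $w_2$ are semi-invariant for one and the same algebraic character $\nu$ of $H$. Let $S(d)$ be the space of semi-invariants with character $\nu^{-d}$. Coprimality gives $I_d=w_1^dS(d)$, and so
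\begin{equation}\label{eqn:Cd}
C_d\cong S(d)\big/\big(w_1S(d+1)+w_2S(d+1)\big).
\end{equation}

Suppose that $\nu$ is trivial. Then $\dim C_d=\dim C_0=1$ for all $d$, so $C^\sharp$ has transcendence degree $2$. This is impossible, because $yz_1$, $yz_2$ and $rz_1$ are algebraically independent in $A^\sharp$.

Hence $\nu$ is non-trivial, and $w_1,w_2$ vanish at the origin of $\h^\perp$. By \eqref{eqn:Cd} for $d=0$, the ideal $J=w_1S(1)+w_2S(1)$ has codimension $1$ in $A^\sharp$. It is therefore the ideal of all elements of positive degree.

We claim that $\nu$ is trivial on $P_0$. The element $yz_1\in J$ has non-zero restriction to $W$. So there are non-zero $P$-semi-invariant polynomials on $W$ with characters $\nu$ and $\nu^{-1}$. They define non-zero sections of a line bundle $\Ll(\alpha,\beta)$ and of its inverse on $Z\times\C^2$, where $(\alpha,\beta)\in\mathbb Z^2$ corresponds to $\nu|_{P_0}$. Thus $\Ll(\alpha,\beta)$ is trivial on a general $M$. Its degrees on the fibres of $\pi_2$ and $\pi_1$ are $2\alpha$ and $2\beta$, which proves the claim.

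It follows that $\nu$ factors through $\G_m$. By Lemma \ref{lemma:fourier}, applied to $K_1$ in place of $K$, the invariants in $S$ of the kernel of $H\to\G_m$ form the ring $A[z]$. So $w_1,w_2\in A[z]_{(m)}$ for some $m\neq0$, and $S(d)=A[z]_{(-md)}$.

The ideal $J$ contains $A_1\otimes\langle z_1,z_2\rangle$, the part of $A[z]$ of bidegree $(1,1)$. As $m\neq0$, this part must be spanned by products in which one factor is a component of $w_1$ or $w_2$ of bidegree $(1,0)$ or $(0,1)$. Hence $m=\pm1$.
\begin{itemize}
\item If $m=-1$, then $w_1,w_2$ lie in the ideal $(z_1,z_2)$. By \eqref{eqn:Cd}, $C_1$ surjects onto $A_1$.
\item If $m=1$, then $A_1$ is spanned by the $(1,0)$-components of $w_1$ and $w_2$, so $\dim A_1\le2$. Moreover $w_1,w_2$ lie in the ideal generated by $A_{>0}$. By \eqref{eqn:Cd}, $C_1$ surjects onto $\langle z_1,z_2\rangle$.
\end{itemize}
In both cases $\dim C_1\ge\dim A_1$.
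\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twists}]
Part (a) follows from Lemma \ref{lemma:dictionary} and Corollary \ref{cor:commutative}.

For (b) we exclude the classes corresponding to $(-1,0)$ and $(0,-1)$. By Lemma \ref{lemma:dictionary} they contain neither $0$ nor $\delta$. Let $\chi$ correspond to any other pair, and put $B=B(\alpha,\beta)$. Proposition \ref{prop:obstruction} and Lemma \ref{lemma:finite} give
$$\dim B_1<\dim A_1<\infty .$$
The inclusion $\gr\Dd_\chi\subset\Pp_0$ respects the degree in $z$. In degree $1$ the two sides have dimensions $2\dim B_1$ and $2\dim A_1$, so the inclusion is strict.

The centre $C$ of $B$ is a graded commutative domain with $C_0=\C$, and the centre of $B^\sharp$ is $C^\sharp$. Since $\dim C_1\le\dim B_1<\dim A_1$, Proposition \ref{prop:grading} shows that $C^\sharp\not\cong A^\sharp$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:shift}]
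Suppose that $\delta'$ is a quantum shift, and put $\lambda=\delta-\delta'$. Dilation of $\g^*$ gives an isomorphism of algebras $\Pp_{2\lambda}\cong\Pp_\lambda$, which rescales the Poisson bracket and so preserves centres. Since $2\delta-\delta'=2\lambda+\delta'$, we obtain from \eqref{eqn:transpose}
$$\Cent(\Pp_0)\cong\Cent(\Dd_{\delta'})\cong\Cent(\Dd_{2\lambda+\delta'})\cong\Cent(\Pp_{2\lambda})\cong\Cent(\Pp_\lambda)\cong\Cent(\Dd_\delta).$$
This contradicts Theorem \ref{thm:twists}.
\end{proof}

\end{document}
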